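\documentclass[reqno]{amsart}

\usepackage[margin=3.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Prime-power multiplicities and the Tverberg problem]{Prime-power multiplicities and the topological Tverberg problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a structural theorem for removing coincidences from a finite-to-one map by appending a small number of coordinates. It says that the only obstacles are certain configurations whose cardinality is a prime power. We then show that, when $r$ is not a prime power, these configurations do not occur for generic maps of the complexes arising in the topological Tverberg problem.

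As an application, we prove the lower bound conjectured by Blagojevi\'c--Frick--Ziegler for the topological Tverberg number $N_r(d)$, up to an error of order $\sqrt d$. This determines the growth rate of $N_r(d)$ for all $r \leq 33$ and for infinitely many other $r$ that are not prime powers; for example $N_6(d) \sim 6d$. We also solve the $r$-fold van Kampen--Flores problem for every $r$, up to an additive constant depending only on $r$.
\end{abstract}

\maketitle

\section{Introduction}

The topological Tverberg problem asks how large a simplex must be before every map to $\R^d$ makes many disjoint faces overlap. Fix an integer $r \geq 2$. A continuous map $f \colon K \to \R^d$ from a finite simplicial complex is an \emph{almost $r$-embedding} if
\[ f(\sigma_1) \cap \dots \cap f(\sigma_r) = \emptyset \]
whenever $\sigma_1, \dots, \sigma_r$ are pairwise disjoint faces of $K$. Let $N_r(d)$ be the least $N$ for which the simplex $\Delta^N$ has no almost $r$-embedding in $\R^d$. The topological Tverberg conjecture predicted that $N_r(d) = (r-1)(d+1)$, as in Tverberg's theorem for affine maps \cite{Tverberg}. This was proved for primes $r$ by B\'ar\'any--Shlosman--Sz\H{u}cs \cite{BSS}, and for prime powers by \"Ozaydin \cite{Ozaydin} and Volovikov \cite{VolovikovT}.

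For every other $r$ the conjecture fails when $d$ is large. The counterexamples, announced by Frick \cite{Frick}, combine an equivariant map of \"Ozaydin, the $r$-fold Whitney trick of Mabillard--Wagner \cite{MW1}, and a reduction due to Gromov \cite{Gromov} and Blagojevi\'c--Frick--Ziegler \cite{BFZ1}. There remains the problem of finding the true size of $N_r(d)$. Blagojevi\'c--Frick--Ziegler conjectured in \cite[Conjecture 5.5]{BFZ2} that, for $r$ not a prime power and $d > r$,
\begin{equation} \label{eq:BFZ}
 N_r(d) = r(d+1) - 1 \, .
\end{equation}
For large $d$ the best lower bound known to us is that of Avvakumov--Karasev--Skopenkov \cite{AKS},
\begin{equation} \label{eq:AKS}
 N_r(d) \geq r(d+1) - 1 - r \left\lceil \frac{d+2}{r+1} \right\rceil .
\end{equation}
The gap between \eqref{eq:BFZ} and \eqref{eq:AKS} is linear in $d$, so even the growth rate of $N_r(d)$ was left open for every $r$ that is not a prime power. For $r = 6$ it was known to lie between $36/7$ and $6$. In this paper we reduce the gap to order $\sqrt d$.

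The loss in \eqref{eq:AKS} comes from the Whitney trick. Its strongest form \cite{MW2,Skopenkov} applies only in dimensions where a generic map has no $(r+1)$-fold points. To approach \eqref{eq:BFZ} one has to work in much smaller codimension, where generic maps have points of arbitrarily high multiplicity.

Our treatment of these points resembles Ragnarsson's method in \cite{Ragnarsson} for completing a $G$-spectrum at the augmentation ideal $I(G)$ of the Burnside ring. Because the indices of the Sylow subgroups of $G$ have no common factor, $I(G)$ contains an element that acts as a unit at every isotropy group whose order is not a prime power. His replacement theorem uses this to discard all such isotropy, leaving the prime-power pieces to be analysed separately. We make the same division, with the multiplicities of a map in place of isotropy groups. An argument that can be phrased in the Burnside ring disposes of every multiplicity that is not a prime power, and a separate argument deals with the prime powers. No Whitney trick is needed.

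To state the result, let $X$ be a compact metric space. An \emph{$r$-system} on $X$ is a closed subset $B \subseteq X^r$, invariant under permutation of the coordinates, in which every tuple has $r$ distinct entries. The set of entries of a tuple in $B$ is called a \emph{forbidden set}. A nonempty finite set $S \subseteq X$ is \emph{balanced} if the forbidden sets $Q \subseteq S$ can be given weights $\lambda_Q \geq 0$ such that
\[ \sum_{Q \ni x} \lambda_Q = 1 \qquad \text{for every } x \in S \, . \]
A balanced set has at least $r$ points.

\begin{maintheorem}[Replacement theorem] \label{mthm:Replacement}
Let $X$ be a compact metric space with an $r$-system, and let $f \colon X \to \R^e$ be a map whose fibres have at most $s$ points, where $s \geq r-1$. Suppose that no fibre of $f$ contains a balanced set of prime-power cardinality. Then there is a map $g \colon X \to \R^{2(s-r+1)}$ such that $(f,g)$ is nonconstant on every forbidden set.
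\end{maintheorem}

The number of new coordinates does not depend on the dimension of $X$. On a simplicial complex we always use the $r$-system of tuples lying in pairwise disjoint faces, and then the conclusion says that $(f,g)$ is an almost $r$-embedding.

The second step is to verify the hypothesis at prime powers. We do this for maps that are generic in the sense of Definition \ref{def:Generic}, and it is here that the number in \eqref{eq:BFZ} appears.

\begin{maintheorem}[Divisibility theorem] \label{mthm:Divisibility}
Let $K$ be a subcomplex of $\Delta^N$, where $N \leq r(e+1)-1$, and let $f \colon K \to \R^e$ be generic. Then every balanced set contained in a fibre of $f$ has cardinality divisible by $r$.
\end{maintheorem}

If $r$ is not a prime power then neither is any multiple of $r$, so the two theorems fit together.

Our first application needs only Theorem \ref{mthm:Replacement}. The $r$-fold van Kampen--Flores problem asks for the least $d = d_r(k)$ such that every finite $k$-dimensional complex has an almost $r$-embedding in $\R^d$. Sarkaria \cite{Sarkaria} and Volovikov \cite{VolovikovVK} solved it for prime powers $r$, where general position gives the optimal dimension. For other $r$ it is shown in \cite{AKS} that $d_r(k) \leq k + \lceil (k+3)/r \rceil$. We find that the answer is governed by the next prime power.

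\begin{maintheorem} \label{mthm:VanKampen}
Let $q$ be the least prime power with $q \geq r$. For every $k \geq 0$,
\[ \left\lfloor \frac{qk}{q-1} \right\rfloor + 1 \;\leq\; d_r(k) \;\leq\; \left\lfloor \frac{qk}{q-1} \right\rfloor + 1 + 2(q-r) \, . \]
\end{maintheorem}

The lower bound is the theorem of Sarkaria and Volovikov. The upper bound improves on \cite{AKS} by an amount linear in $k$ whenever $q \geq r+2$, which first happens for $r = 14$. When $q = r+1$ the bound in \cite{AKS} has the same slope and a constant at least as good.

The main application is to the Tverberg problem.

\begin{maintheorem} \label{mthm:Tverberg}
Suppose that $r$ is not a prime power.
\begin{enumerate}
\item[(a)] For every $d \geq 1$,
\[ N_r(d) > r(d+1) - 1 - r\sqrt{8d} \, . \]
\item[(b)] If $r+1$ is a prime power or $2r+1$ is a prime, then also $N_r(d) \leq r(d+1)-1$, and hence
\[ \lim_{d \to \infty} \frac{N_r(d)}{d} = r \, . \]
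\end{enumerate}
\end{maintheorem}

Part (a) is stronger than \eqref{eq:AKS} for $d \geq 8(r+1)^2$. Part (b) applies to every $r \leq 33$ that is not a prime power, and to $r = p-1$ for each of the infinitely many primes $p \equiv 1 \pmod 6$. For these $r$ it settles the asymptotic form of \eqref{eq:BFZ}. We do not prove the exact formula \eqref{eq:BFZ} for any $r$. For the values not covered by part (b), the first being $r = 34$, we prove only the lower half of the asymptotic statement.

Several ingredients come from earlier work. The self-map of a sphere in Section \ref{sec:Burnside}, and the equivariant maps derived from it, are due to Avvakumov--Karasev--Skopenkov \cite{AKS}, who extended the result of \"Ozaydin; we reprove them from the point of view of \cite{Ragnarsson}. Separating double points by means of an equivariant map and extra coordinates is a standard way to lift maps to embeddings (see \cite{Melikhov}). The upper bound in Theorem \ref{mthm:Tverberg}(b) is well known when $r+1$ is a prime power. When $2r+1$ is prime we obtain it by the method of Frick--Sober\'on \cite{FS}. Their preprint announced this bound for all $r$, but we understand that it was withdrawn, and we do not rely on it. What is new here is Theorems \ref{mthm:Replacement} and \ref{mthm:Divisibility} and the almost embeddings that they produce.

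\subsection*{Outline}
The next three sections are preparatory. Section \ref{sec:GeneralPosition} recalls the facts we need about almost embeddings and constructs generic maps. Section \ref{sec:Clusters} extracts a covering space from the fibres of a map, and Section \ref{sec:Burnside} uses the Burnside ring to separate the sheets of a covering. Theorem \ref{mthm:Replacement} is proved in Section \ref{sec:Replacement}, and Theorem \ref{mthm:Divisibility} in Section \ref{sec:Divisibility}. Theorems \ref{mthm:VanKampen} and \ref{mthm:Tverberg} are deduced in Section \ref{sec:Applications}.

\section{Almost embeddings and general position} \label{sec:GeneralPosition}

Throughout the paper, maps are continuous, and a prime power is a number $p^a$ with $p$ prime and $a \geq 1$. Simplicial complexes are finite and carry the metric inherited from a standard simplex. The \emph{support} $\supp(x)$ of a point is the smallest face containing it. A set or tuple of points is \emph{$\delta$-separated} if any two of its points are at distance at least $\delta$.

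The tuples lying in pairwise disjoint faces of a complex $K$ are exactly those with pairwise disjoint supports. They form a finite union of products of faces, and hence an $r$-system on $K$.

We use two classical theorems, both only for showing that almost embeddings do not exist.

\begin{theorem}[\cite{BSS,Ozaydin,VolovikovT}] \label{thm:TopTverberg}
If $q$ is a prime power and $N \geq (q-1)(d+1)$, then $\Delta^N$ has no almost $q$-embedding in $\R^d$.
\end{theorem}

\begin{theorem}[\cite{Dold}] \label{thm:Dold}
If a nontrivial finite group acts freely on the spheres $S^m$ and $S^n$, and $m > n$, then there is no equivariant map $S^m \to S^n$.
\end{theorem}

The following reduction passes from a skeleton to the whole simplex.

\begin{lemma}[\cite{Gromov,BFZ1}] \label{lem:Constraint}
Let $k \geq 0$ and $N = r(k+2)-2$. If the $k$-skeleton $K$ of $\Delta^N$ has an almost $r$-embedding in $\R^d$, then $\Delta^N$ has an almost $r$-embedding in $\R^{d+1}$.
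\end{lemma}

\begin{proof}
Extend the almost $r$-embedding to a map $f \colon \Delta^N \to \R^d$, and put $F(x) = (f(x), \dist(x,K))$. Suppose that $F$ takes the same value at points $x_1, \dots, x_r$ with pairwise disjoint supports. There are fewer than $r(k+2)$ vertices, so some $x_i$ lies in $K$. The last coordinate of $F$ then forces all the $x_i$ to lie in $K$, contrary to the choice of $f$.
\end{proof}

We need a notion of general position that applies to all tuples of distinct points, including those with overlapping supports.

\begin{definition} \label{def:Generic}
A map $f \colon K \to \R^e$ is \emph{generic} if, for any $j \geq 2$ and any distinct points $x_1, \dots, x_j$ in one fibre of $f$,
\[ \sum_{i=1}^j \dim \supp(x_i) \geq (j-1)e \, . \]
\end{definition}

Generic maps are not required to be piecewise linear. Their existence follows from a Baire category argument of the kind used by Hurewicz \cite{Hurewicz}.

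\begin{lemma} \label{lem:Generic}
For every complex $K$ and every $e \geq 1$ there is a generic map $K \to \R^e$.
\end{lemma}

\begin{proof}
Fix $n \geq 1$ and faces $\sigma_1, \dots, \sigma_j$, not necessarily distinct, with $\sum_i \dim \sigma_i < (j-1)e$. Let $O$ be the set of maps $K \to \R^e$ that are nonconstant on every $(1/n)$-separated tuple in $\sigma_1 \times \dots \times \sigma_j$. These tuples form a compact set, so $O$ is open in the Banach space $C(K,\R^e)$. There are countably many such sets $O$, and a map belonging to all of them is generic. By Baire's theorem it suffices to show that $O$ is dense.

Take a subdivision of $K$ of mesh less than $1/(2n)$, and let $L$ be the finite-dimensional vector space of maps to $\R^e$ that are affine on its simplices. A $(1/n)$-separated tuple in $\prod_i \sigma_i$ lies in a product $\prod_i \tau_i$, where the $\tau_i \subseteq \sigma_i$ are pairwise disjoint simplices of the subdivision. For each $(x_1, \dots, x_j) \in \prod_i \tau_i$, evaluation at these points is a linear surjection $L \to (\R^e)^j$, because the $\tau_i$ have disjoint vertex sets. Hence the semialgebraic set
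\[ \Big\{ (f,x) \in L \times \prod_i \tau_i \;\Big|\; f(x_1) = \dots = f(x_j) \Big\} \]
has dimension $\dim L + \sum_i \dim \tau_i - (j-1)e$, which is less than $\dim L$. Its projection to $L$ is therefore nowhere dense. There are finitely many choices of the $\tau_i$, so $O \cap L$ is dense in $L$. Every map is uniformly approximated by elements of $L$ once the subdivision is fine enough, so $O$ is dense.
\end{proof}

\section{Clusters and covering spaces} \label{sec:Clusters}

The fibres of a map that have exactly $j$ points need not form a covering of a compact space, since points of a fibre can collide. We get around this by grouping nearby points. Write $D(x,\eps)$ for the open ball of radius $\eps$ about $x$.

Let $X$ be a compact metric space, let $h \colon X \to \R^n$ be a map with fibres $F_y = h^{-1}(y)$, and let $Y \subseteq \R^n$ be compact. Let $0 < 10\eps \leq \delta$, and assume that
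\begin{equation} \label{eq:Gap}
\parbox{0.8\textwidth}{for each $y \in Y$, the fibre $F_y$ contains a $\delta$-separated set of $j$ points, but no $\eps$-separated set of $j+1$ points.}
\end{equation}
A \emph{chart} consists of an open set $U \subseteq Y$ and a $\delta$-separated tuple $(x_1, \dots, x_j)$ lying in one fibre of $h$, such that
\[ F_y \subseteq D(x_1,\eps) \cup \dots \cup D(x_j,\eps) \qquad \text{for all } y \in U \, . \]

\begin{lemma} \label{lem:Clusters}
Under assumption \eqref{eq:Gap}, the charts cover $Y$. Moreover, there are a $j$-sheeted covering $E \to Y$ and a map $\kappa \colon h^{-1}(Y) \to E$ over $Y$ with the following properties.
\begin{enumerate}
\item[(a)] Each chart gives a trivialization $E|_U \cong U \times \{1, \dots, j\}$ in which $\kappa(x) = (h(x), i)$ for $x \in h^{-1}(U) \cap D(x_i,\eps)$.
\item[(b)] For $y \in Y$, every $\delta$-separated set of $j$ points in $F_y$ is mapped by $\kappa$ onto the fibre $E_y$.
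\end{enumerate}
\end{lemma}

\begin{proof}
Given $y_0 \in Y$, choose a $\delta$-separated tuple $(x_1, \dots, x_j)$ in $F_{y_0}$. The balls $D(x_i,\eps)$ cover $F_{y_0}$, since a point outside them would complete an $\eps$-separated set of $j+1$ points. The image under $h$ of the complement of these balls is compact and misses $y_0$. Its complement $U$ in $Y$ therefore gives a chart containing $y_0$.

Now take any chart and any $y \in U$. Points in the same ball are at distance less than $2\eps < \delta/2$, and points in different balls are at distance more than $\delta - 2\eps > \delta/2$. In particular, a $\delta$-separated set of $j$ points in $F_y$ has one point in each ball, and such a set exists by \eqref{eq:Gap}. It follows that being at distance less than $\delta/2$ is an equivalence relation on $F_y$, whose classes are the $j$ nonempty sets $F_y \cap D(x_i,\eps)$. We call these classes \emph{clusters}.

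Let $E$ be the set of all clusters in the fibres over $Y$, and let $\kappa$ send a point to its cluster. Each chart numbers the clusters over $U$. Consider two charts, with tuples $(x_i)$ and $(x'_l)$. If a cluster has number $i$ in the first and number $l$ in the second, then $D(x_i,\eps)$ meets $D(x'_l,\eps)$. Since $4\eps < \delta$, the ball $D(x_i,\eps)$ meets at most one of the balls $D(x'_l,\eps)$. Thus the two numberings differ by a permutation that is constant on the overlap of the charts. The charts therefore make $E$ into a covering space of $Y$ satisfying (a). The formula in (a) shows that $\kappa$ is continuous, and (b) was shown in the previous paragraph.
\end{proof}

\section{The Burnside ring and separation of sheets} \label{sec:Burnside}

In this section $j \geq 2$ is not a prime power, and $G$ is the symmetric group on $\{1, \dots, j\}$. We show that every $j$-sheeted covering of a compact metric space carries a map to the plane that is nonconstant on each fibre. Lemma \ref{lem:DegreeZero} and the equivariant form of Proposition \ref{prop:Separation} are results of \cite{AKS}.

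\subsection{An element of the augmentation ideal}

The Burnside ring $A(G)$ is the Grothendieck ring of finite $G$-sets. For a subgroup $H$, counting $H$-fixed points defines a homomorphism $\phi^H \colon A(G) \to \Z$, and the augmentation ideal $I(G)$ is the kernel of $\phi^1$. By \cite[Lemma 5.4]{Ragnarsson}, $\phi^H(I(G)) = \Z$ when the order of $H$ is divisible by two primes. This applies to every transitive subgroup of $G$. The same argument gives a single element that serves for all of them.

For a prime $p \leq j$, the orbits of a Sylow $p$-subgroup of $G$ have sizes that are powers of $p$, so this subgroup is not transitive. It is therefore contained in the stabilizer $H_p$ of a nonempty proper subset $A_p \subset \{1, \dots, j\}$. The index $|G:H_p|$ divides $j!$ and is prime to $p$, so these indices have greatest common divisor $1$. Choose integers $a_p$ with
\begin{equation} \label{eq:Bezout}
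 \sum_{p \leq j} a_p \, |G:H_p| = 1 \, .
\end{equation}
Then
\[ \beta = [G/G] - \sum_{p \leq j} a_p \, [G/H_p] \]
lies in $I(G)$, and $\phi^H(\beta) = 1$ for every transitive subgroup $H$.

\subsection{A self-map of degree zero}

Let $V$ be the space of tuples $(z_1, \dots, z_j) \in (\R^2)^j$ with $\sum_i z_i = 0$, on which $G$ acts by permuting the entries, and let $S(V)$ be its unit sphere. We realize $\beta$ by starting from the identity of $S(V)$ and modifying it near one orbit for each term $\pm[G/H_p]$.

\begin{lemma} \label{lem:DegreeZero}
There is a $G$-map $\psi \colon S(V) \to S(V)$ that is non-equivariantly null-homotopic.
\end{lemma}

\begin{proof}
The fixed set $S(V)^{H_p}$ consists of the unit vectors that are constant on $A_p$ and on its complement, and it is a circle. The two values of such a vector are different, so its isotropy group is exactly $H_p$. For each $p$ choose $|a_p|$ points on this circle, with all the chosen points in different orbits. Choose $0 < \rho < \pi/2$ so small that the closed geodesic discs of radius $2\rho$ about the points of these orbits are pairwise disjoint.

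Let $x$ be one of the points chosen for $p$, and let $T$ be the orthogonal complement of $x$ in $V$. For a unit vector $v \in T$ write $[\theta, v] = (\cos\theta) x + (\sin\theta) v$. Let $R \colon T \to T$ be either the identity or the reflection in the hyperplane orthogonal to the line $T^{H_p}$. Both commute with $H_p$. On the disc about $x$ define an $H_p$-map by
\[
\psi[\theta, v] =
\begin{cases}
[\pi(1 - \theta/\rho), \, Rv] & \text{if } 0 \leq \theta \leq \rho, \\
[2(\theta - \rho), \, v] & \text{if } \rho \leq \theta \leq 2\rho .
\end{cases}
\]
This is continuous, and it is the identity on the boundary of the disc. It sends the boundary of the inner disc $\theta \leq \rho$ to $x$, and induces a homeomorphism from the inner disc modulo its boundary onto $S(V)$. The two choices of $R$ give this homeomorphism opposite degrees. Choose the one whose degree has sign opposite to that of $a_p$.

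Extend $\psi$ equivariantly to the translates of the discs, and by the identity elsewhere. If the inner discs were sent to their centres instead, the map would be homotopic to the identity. Hence the degree of $\psi$ is $1$ plus the sum of the degrees contributed by the inner discs. Discs in the same orbit contribute equally, so by \eqref{eq:Bezout}
\[ \deg \psi = 1 - \sum_p a_p \, |G:H_p| = \phi^1(\beta) = 0 \, . \]
A self-map of a sphere of degree zero is null-homotopic.
\end{proof}

\subsection{Maps on covering spaces}

The map $\psi$ kills every obstruction on a free $G$-complex, whatever its dimension.

\begin{proposition} \label{prop:Separation}
Let $E \to Y$ be a $j$-sheeted covering of a compact metric space, where $j \geq 2$ is not a prime power. Then there is a map $u \colon E \to \R^2$ that is nonconstant on every fibre.
\end{proposition}

\begin{proof}
We first show that every finite free $G$-CW complex $Z$ admits a $G$-map to $S(V)$. There is such a map on the $0$-skeleton. Given a $G$-map $\alpha$ on the $n$-skeleton, the composite $\psi \alpha$ is null-homotopic on the boundary of each $(n+1)$-cell. It therefore extends over one cell in each orbit, and then equivariantly over the $(n+1)$-skeleton.

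Let $P$ be the space of pairs $(y,\nu)$, where $y \in Y$ and $\nu \colon \{1, \dots, j\} \to E_y$ is a bijection. This is a principal $G$-bundle over $Y$, with $\gamma \cdot (y,\nu) = (y, \nu\gamma^{-1})$. A finite trivializing cover and a subordinate partition of unity give a $G$-map from $P$ to a finite join $G * \dots * G$, which is a finite free $G$-CW complex. Hence there is a $G$-map $\Psi \colon P \to S(V)$. Put
\[ u(\nu(i)) = \Psi(y,\nu)_i \, . \]
Equivariance makes $u$ well defined, and local sections of $P$ show that it is continuous. The values of $u$ on a fibre have sum zero and are not all zero, so they are not all equal.
\end{proof}

\section{The replacement theorem} \label{sec:Replacement}

In this section $X$ is a compact metric space with an $r$-system $B$, and $f \colon X \to \R^e$ is a map. Since $B$ is compact, there is $\delta_0 > 0$ such that every forbidden set is $\delta_0$-separated.

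We prove Theorem \ref{mthm:Replacement} by reducing, one at a time, the number of clusters in the fibres that contain a forbidden set. When this number is not a prime power, Proposition \ref{prop:Separation} does the work. When it is a prime power we use the absence of balanced sets, which the next lemma converts into linear inequalities.

For a tuple $x = (x_1, \dots, x_j)$ and $\eps \geq 0$, let $\calH_\eps(x)$ be the family of $r$-element sets $\{i_1, \dots, i_r\} \subseteq \{1, \dots, j\}$ for which some $(b_1, \dots, b_r) \in B$ satisfies $\dist(b_l, x_{i_l}) \leq \eps$ for all $l$. This family increases with $\eps$.

\begin{lemma} \label{lem:Weights}
Let $j \geq r$, and suppose that no fibre of $f$ contains a balanced set of $j$ points. For every $\delta > 0$ there is $\eps_0 > 0$ with the following property. If $x$ is a $\delta$-separated $j$-tuple in a fibre of $f$, then some $w \in \R^j$ satisfies
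\[ \sum_{i=1}^j w_i = 0 \qquad \text{and} \qquad \sum_{i \in A} w_i > 0 \quad \text{for all } A \in \calH_{\eps_0}(x) \, . \]
\end{lemma}

\begin{proof}
Put $c = (r/j, \dots, r/j) \in \R^j$. For a family $\calH$ of $r$-element sets, let $C(\calH)$ be the convex hull of the indicator vectors $1_A$ with $A \in \calH$. Let $T$ be the compact set of $\delta$-separated $j$-tuples on which $f$ is constant. We claim that there is $\eps_0 > 0$ such that $c \notin C(\calH_{\eps_0}(x))$ for all $x \in T$.

If not, there are $x^n \in T$ with $c \in C(\calH_{1/n}(x^n))$. After passing to a subsequence, the $x^n$ converge to some $x \in T$, and the families $\calH_{1/n}(x^n)$ are all equal to one family $\calH$. Since $B$ is closed, $\calH \subseteq \calH_0(x)$. Writing $c$ as a convex combination of the $1_A$ with $A \in \calH$, and multiplying the coefficients by $j/r$, shows that $\{x_1, \dots, x_j\}$ is balanced. This contradiction proves the claim.

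For $x \in T$, a separating hyperplane now gives $w$ with $\langle w, 1_A \rangle > \langle w, c \rangle$ for all $A \in \calH_{\eps_0}(x)$. The vectors $1_A$ and $c$ all have coordinate sum $r$, so these inequalities survive when a constant vector is subtracted from $w$. We may thus assume that $\sum_i w_i = 0$, and then $\langle w, c \rangle = 0$.
\end{proof}

The inductive statement is the following.

\begin{proposition} \label{prop:Induction}
Let $f$ and $s$ satisfy the hypotheses of Theorem \ref{mthm:Replacement}, and let $r-1 \leq j \leq s$. For every $\delta > 0$ there is a map $g \colon X \to \R^{2(s-j)}$ such that no fibre of $(f,g)$ contains both a forbidden set and a $\delta$-separated set of $j+1$ points.
\end{proposition}

\begin{proof}
We use downward induction on $j$. The case $j = s$ holds because the fibres of $f$ have at most $s$ points. Assume the statement for some $j \geq r$, and fix $\delta > 0$.

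Choose $\eps > 0$ with $10\eps \leq \min(\delta, \delta_0)$. If $j$ is a prime power, then Lemma \ref{lem:Weights} applies, and we also require that $\eps \leq \eps_0$. This choice depends only on $f$, $B$, $j$ and $\delta$. Apply the inductive hypothesis with $\eps$ in place of $\delta$ to obtain $g \colon X \to \R^{2(s-j)}$, and put $h = (f,g)$.

Let $Y$ be the set of values $y$ for which the fibre $F_y$ of $h$ contains both a forbidden set and a $\delta$-separated set of $j$ points. Each of these two conditions defines the continuous image of a compact set of tuples, so $Y$ is compact. By the choice of $g$, assumption \eqref{eq:Gap} holds. Let $E \to Y$ and $\kappa$ be as in Lemma \ref{lem:Clusters}. We claim that there is a map $u \colon E \to \R^2$ that is nonconstant on every fibre.

If $j$ is not a prime power, this is Proposition \ref{prop:Separation}. Suppose that $j$ is a prime power, and consider a chart with open set $U$ and tuple $x$. This tuple lies in a fibre of $h$, and hence in a fibre of $f$, so Lemma \ref{lem:Weights} provides a vector $w$ for it. Let $u_U \colon E|_U \to \R$ take the value $w_i$ on the $i$-th sheet. For $y \in U$, the points of a forbidden set $Q \subseteq F_y$ lie in $r$ different balls $D(x_i,\eps)$, since $2\eps < \delta_0$. The indices of these balls form a member of $\calH_{\eps_0}(x)$. Therefore, for all $y \in U$,
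\begin{equation} \label{eq:Convex}
 \sum_{z \in E_y} u_U(z) = 0 \qquad \text{and} \qquad \sum_{b \in Q} u_U(\kappa(b)) > 0 \quad \text{for all forbidden } Q \subseteq F_y \, .
\end{equation}
These conditions are preserved by convex combinations. Combining finitely many of the $u_U$ by a partition of unity on $Y$, we obtain $u \colon E \to \R \subseteq \R^2$ satisfying \eqref{eq:Convex} for all $y \in Y$. Each such $F_y$ contains a forbidden set, so $u$ takes a positive value on $E_y$. Its values on $E_y$ have sum zero, so it is nonconstant there. This proves the claim.

By the Tietze extension theorem, $u\kappa$ extends from the closed set $h^{-1}(Y)$ to a map $g' \colon X \to \R^2$. Suppose that a fibre of $(h,g')$ contains a forbidden set and a $\delta$-separated set $S$ of $j$ points. Then this fibre lies in $F_y$ for some $y \in Y$, and $\kappa(S) = E_y$ by Lemma \ref{lem:Clusters}(b). Since $g'$ is constant on $S$, the map $u$ is constant on $E_y$, which is a contradiction. Thus $(g,g') \colon X \to \R^{2(s-j+1)}$ establishes the statement for $j-1$.
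\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm:Replacement}]
Apply Proposition \ref{prop:Induction} with $j = r-1$ and $\delta = \delta_0$. A forbidden set is itself a $\delta_0$-separated set of $r$ points, so no fibre of $(f,g)$ contains one.
\end{proof}

\section{The divisibility theorem} \label{sec:Divisibility}

In a balanced set, a given vertex can belong to at most a fraction $1/r$ of the supports. This is the usual bound for an independent set in a graph with a fractional cover by cliques. When the cardinality of the set is not divisible by $r$ the bound can be rounded down, and the rounding gains just enough to contradict genericity.

\begin{proof}[Proof of Theorem \ref{mthm:Divisibility}]
Let $S$ be a balanced set of $j$ points in a fibre of $f$, with weights $\lambda_Q$. Summing the defining equations over $S$ gives $\sum_Q \lambda_Q = j/r$. For a vertex $v$ of $\Delta^N$, let $S_v$ be the set of points of $S$ whose support contains $v$. The points of a forbidden set have disjoint supports, so each $Q$ contains at most one point of $S_v$. Hence
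\[ |S_v| = \sum_{x \in S_v} \sum_{Q \ni x} \lambda_Q \leq \sum_Q \lambda_Q = \frac{j}{r} \, . \]

Suppose that $r$ does not divide $j$. Then $r|S_v| \leq j-1$ for every $v$. There are $N+1 \leq r(e+1)$ vertices, so
\[ \sum_{x \in S} \dim \supp(x) = \sum_v |S_v| - j \leq (e+1)(j-1) - j = (j-1)e - 1 \, . \]
This is impossible, since $f$ is generic.
\end{proof}

The bound on $N$ is sharp when $r+1$ is a prime power. Indeed, for $N = r(e+1)$, Theorem \ref{thm:TopTverberg} gives $r+1$ points with pairwise disjoint supports in one fibre of any map $\Delta^N \to \R^e$. They form a balanced set, with weight $1/r$ on each subset of $r$ points.

Together, Theorems \ref{mthm:Replacement} and \ref{mthm:Divisibility} produce almost embeddings in small codimension.

\begin{proposition} \label{prop:Skeleton}
Suppose that $r$ is not a prime power, and let $k \geq 0$ and $t \geq 1$ be integers. Every $k$-dimensional complex with at most $r(k+t+1)$ vertices has an almost $r$-embedding in $\R^m$, where
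\[ m = k + t + 2\max\big(0, \, \lfloor k/t \rfloor + 2 - r\big) \, . \]
\end{proposition}

\begin{proof}
Put $e = k+t$, and choose a generic map $f$ to $\R^e$ by Lemma \ref{lem:Generic}. If a fibre of $f$ contains $j$ distinct points, then $jk \geq (j-1)(k+t)$, and so $j \leq 1 + k/t$. Thus the fibres have at most
\[ s = \max\big(r-1, \, 1 + \lfloor k/t \rfloor\big) \]
points. By Theorem \ref{mthm:Divisibility}, the cardinality of a balanced set in a fibre is a multiple of $r$, and hence not a prime power. Theorem \ref{mthm:Replacement} now gives an almost $r$-embedding in dimension $e + 2(s-r+1) = m$.
\end{proof}

\section{Almost embeddings of complexes and simplices} \label{sec:Applications}

We begin with arbitrary complexes. Here there is no bound on the number of vertices, so Theorem \ref{mthm:Divisibility} is not available. Instead we choose the dimension so that no prime-power multiplicity of size at least $r$ occurs at all.

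\begin{proof}[Proof of Theorem \ref{mthm:VanKampen}]
Put $e = \lfloor qk/(q-1) \rfloor + 1$. This is the least integer with $qk < (q-1)e$.

Let $K$ have dimension $k$, and let $f \colon K \to \R^e$ be generic. No fibre of $f$ contains $q$ distinct points. A balanced set in a fibre therefore has at least $r$ and at most $q-1$ points, and by the choice of $q$ there is no prime power in this range. Theorem \ref{mthm:Replacement}, with $s = q-1$, gives an almost $r$-embedding of $K$ in $\R^{e + 2(q-r)}$.

For the lower bound, suppose that the $k$-skeleton of $\Delta^{q(k+2)-2}$ has an almost $r$-embedding in $\R^d$. This is also an almost $q$-embedding, so Lemma \ref{lem:Constraint} gives an almost $q$-embedding of the simplex in $\R^{d+1}$. By Theorem \ref{thm:TopTverberg} we have $q(k+2) - 2 < (q-1)(d+2)$. This says that $qk < (q-1)d$, so $d \geq e$.
\end{proof}

We turn to simplices, starting with the upper bound. The second case of the following proof uses the idea of Frick--Sober\'on \cite{FS} of arranging a prime number of overlapping faces in a cycle.

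\begin{proposition} \label{prop:Upper}
If $r+1$ is a prime power or $2r+1$ is a prime, then $N_r(d) \leq r(d+1)-1$.
\end{proposition}

\begin{proof}
Put $N = r(d+1)-1$, and let $f \colon \Delta^N \to \R^d$ be a map. Add a vertex $v_*$, and extend $f$ over $\Delta^{N+1}$.

If $r+1$ is a prime power, Theorem \ref{thm:TopTverberg} gives $r+1$ pairwise disjoint faces of $\Delta^{N+1}$ whose images have a common point. At most one of them contains $v_*$, and the others show that the original map is not an almost $r$-embedding.

Now let $p = 2r+1$ be prime. Let $J$ be the space of nonnegative matrices $(a_{v,i})$, with rows indexed by the vertices of $\Delta^{N+1}$ and columns by $\Z/p$, whose entries have sum $1$ and in which each row vanishes outside some two consecutive columns. This is the join of $N+2$ copies of the boundary of a $p$-gon. It is thus a sphere of dimension $2N+3$, on which $\Z/p$ acts freely by rotating the columns.

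Let $\mu_i$ be the sum of the $i$-th column. When $\mu_i > 0$, dividing that column by $\mu_i$ gives a point $x_i \in \Delta^{N+1}$. Define an equivariant map
\[ \Phi \colon J \longrightarrow (\R^{d+1})^p , \qquad \Phi(a) = \big( \mu_i, \, \mu_i f(x_i) \big)_{i \in \Z/p} \, , \]
where the $i$-th entry is zero if $\mu_i = 0$. It is continuous because $f$ is bounded. The orthogonal complement of the diagonal in $(\R^{d+1})^p$ has dimension $(p-1)(d+1) = 2N+2$, and $\Z/p$ acts freely on its unit sphere. If $\Phi$ missed the diagonal, projecting and normalizing would give an equivariant map $S^{2N+3} \to S^{2N+1}$, contrary to Theorem \ref{thm:Dold}.

Hence there is a point of $J$ at which every $\mu_i$ equals $1/p$ and all the $f(x_i)$ agree. After a rotation, the row of $v_*$ vanishes outside the columns $2r$ and $0$. The $r$ points $x_1, x_3, \dots, x_{2r-1}$ then lie in $\Delta^N$. No two of their indices are consecutive modulo $p$, so their supports are pairwise disjoint. Again the original map is not an almost $r$-embedding.
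\end{proof}

For the lower bound it remains to choose $t$ in Proposition \ref{prop:Skeleton}. Increasing $t$ uses more coordinates for general position and fewer for the replacement theorem, and the two costs are about equal when $t$ is near $\sqrt{2k}$.

\begin{proof}[Proof of Theorem \ref{mthm:Tverberg}]
Part (b) follows from part (a) and Proposition \ref{prop:Upper}, so we prove (a). If $d < 8$, the asserted bound is less than $r-1$. It then holds because a simplex with fewer than $r$ vertices has no $r$ pairwise disjoint faces.

Let $d \geq 8$, and put
\[ k = \big\lfloor d - \sqrt{8d} \big\rfloor \geq 0 \, , \qquad t = \big\lceil \sqrt{2d} \big\rceil \, , \qquad N = r(k+2)-2 \, . \]
The $k$-skeleton of $\Delta^N$ has $r(k+2)-1 \leq r(k+t+1)$ vertices. By Proposition \ref{prop:Skeleton} and Lemma \ref{lem:Constraint}, the simplex $\Delta^N$ has an almost $r$-embedding in $\R^{m+1}$, with $m$ as in that proposition. Since $r \geq 6$ and $2k/t \leq \sqrt{2d}$, we have
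\[ m + 1 \leq k + \sqrt{2d} + 2 + \max\big(0, \, \sqrt{2d} - 8\big) \leq k + 2\sqrt{2d} \leq d \, . \]
Thus $\Delta^N$, and with it every smaller simplex, has an almost $r$-embedding in $\R^d$. As $k > d - \sqrt{8d} - 1$, we conclude that
\[ N_r(d) \geq r(k+2) - 1 > r(d+1) - 1 - r\sqrt{8d} \, . \qedhere \]
\end{proof}

Among the integers $r \leq 33$ that are not prime powers, $r+1$ is a prime power except when $r$ is $14$, $20$, $21$ or $33$. In those four cases $2r+1$ is the prime $29$, $41$, $43$ or $67$. Together with the topological Tverberg theorem, this gives for all $2 \leq r \leq 33$
\[
\lim_{d \to \infty} \frac{N_r(d)}{d} =
\begin{cases}
r-1 & \text{if $r$ is a prime power,} \\
r & \text{otherwise.}
\end{cases}
\]

\begin{thebibliography}{99}

\bibitem{AKS}
S.~Avvakumov, R.~Karasev and A.~Skopenkov, \emph{Stronger counterexamples to the topological Tverberg conjecture}, Combinatorica \textbf{43} (2023), 717--727.

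\bibitem{BSS}
I.~B\'ar\'any, S.~B.~Shlosman and A.~Sz\H{u}cs, \emph{On a topological generalization of a theorem of Tverberg}, J. London Math. Soc. (2) \textbf{23} (1981), 158--164.

\bibitem{BFZ1}
P.~V.~M.~Blagojevi\'c, F.~Frick and G.~M.~Ziegler, \emph{Tverberg plus constraints}, Bull. London Math. Soc. \textbf{46} (2014), 953--967.

\bibitem{BFZ2}
P.~V.~M.~Blagojevi\'c, F.~Frick and G.~M.~Ziegler, \emph{Barycenters of polytope skeleta and counterexamples to the topological Tverberg conjecture, via constraints}, J. Eur. Math. Soc. \textbf{21} (2019), 2107--2116.

\bibitem{Dold}
A.~Dold, \emph{Simple proofs of some Borsuk--Ulam results}, Contemp. Math. \textbf{19} (1983), 65--69.

\bibitem{Frick}
F.~Frick, \emph{Counterexamples to the topological Tverberg conjecture}, Oberwolfach Rep. \textbf{12} (2015), 318--321.

\bibitem{FS}
F.~Frick and P.~Sober\'on, \emph{The topological Tverberg problem beyond prime powers}, arXiv:2005.05251.

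\bibitem{Gromov}
M.~Gromov, \emph{Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry}, Geom. Funct. Anal. \textbf{20} (2010), 416--526.

\bibitem{Hurewicz}
W.~Hurewicz, \emph{\"Uber Abbildungen von endlichdimensionalen R\"aumen auf Teilmengen Cartesischer R\"aume}, Sitzungsber. Preuss. Akad. Wiss. (1933), 754--768.

\bibitem{MW1}
I.~Mabillard and U.~Wagner, \emph{Eliminating higher-multiplicity intersections, I. A Whitney trick for Tverberg-type problems}, arXiv:1508.02349.

\bibitem{MW2}
I.~Mabillard and U.~Wagner, \emph{Eliminating higher-multiplicity intersections, II. The deleted product criterion in the $r$-metastable range}, arXiv:1601.00876.

\bibitem{Melikhov}
S.~A.~Melikhov, \emph{Lifting generic maps to embeddings. The double point obstruction}, preprint.

\bibitem{Ozaydin}
M.~\"Ozaydin, \emph{Equivariant maps for the symmetric group}, preprint, University of Wisconsin--Madison, 1987.

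\bibitem{Ragnarsson}
K.~Ragnarsson, \emph{Completion of $G$-spectra and stable maps between classifying spaces}, Adv. Math. \textbf{227} (2011), 1539--1561.

\bibitem{Sarkaria}
K.~S.~Sarkaria, \emph{A generalized van Kampen--Flores theorem}, Proc. Amer. Math. Soc. \textbf{111} (1991), 559--565.

\bibitem{Skopenkov}
A.~Skopenkov, \emph{Eliminating higher-multiplicity intersections in the metastable dimension range}, arXiv:1704.00143.

\bibitem{Tverberg}
H.~Tverberg, \emph{A generalization of Radon's theorem}, J. London Math. Soc. \textbf{41} (1966), 123--128.

\bibitem{VolovikovT}
A.~Yu.~Volovikov, \emph{On a topological generalization of the Tverberg theorem}, Math. Notes \textbf{59} (1996), 324--326.

\bibitem{VolovikovVK}
A.~Yu.~Volovikov, \emph{On the van Kampen--Flores theorem}, Math. Notes \textbf{59} (1996), 477--481.

\end{thebibliography}

\end{document}
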